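\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{define}{Definition}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}

\title{A Proof of the Alon--Krivelevich--Sudakov Conjecture\\ on Sizes of Induced Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an $n$-vertex graph $G$ with no clique or independent set of more than $(\frac13-\delta)n$ vertices has an induced subgraph with exactly $x$ edges for every integer $0\le x\le c_\delta\, e(G)$. This settles a conjecture of Alon, Krivelevich and Sudakov, and the constant $\frac13$ is best possible. We also show that the theorem of Kwan, Sah, Sauermann and Sawhney which resolved the Erd\H{o}s--McKay conjecture remains true when the logarithmic bound on homogeneous sets is relaxed to a linear one.
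\end{abstract}

\section{Introduction}
We study which integers occur as the number of edges in an induced subgraph of a given graph. Let $G$ have $n$ vertices and $e(G)$ edges, let $\hom(G)$ be the size of its largest homogeneous set (clique or independent set), and put
$$\Phi(G):=\{e(H): H\text{ is an induced subgraph of }G\}.$$
For a complete graph, $\Phi(G)$ contains only triangular numbers. Our main result is that gaps near the bottom of $\Phi(G)$ require a homogeneous set on about a third of the vertices. For every $\delta>0$ there is $c>0$ such that
$$\hom(G)\le\left(\tfrac13-\delta\right)n\quad\Longrightarrow\quad\{0,1,\dots,\lfloor c\,e(G)\rfloor\}\subset\Phi(G).$$

\subsection{History}
A graph is $C$-Ramsey if $\hom(G)\le C\log n$. Such graphs have $\Omega(n^2)$ edges \cite{ESz}, and Erd\H{o}s and McKay \cite{Erd} conjectured that for them $\Phi(G)$ contains every integer up to $c_Cn^2$. Calkin, Frieze and McKay \cite{CFM} verified this for random graphs. In 2003, Alon, Krivelevich and Sudakov \cite{AKS} obtained every integer up to $n^{c_C}$ in all $C$-Ramsey graphs.

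The paper \cite{AKS} also considered a far weaker hypothesis. It showed that $\hom(G)\le n/14$ gives every integer up to $e^{\Omega(\sqrt{\log n})}$, and conjectured that $\hom(G)\le n/4$ gives every integer up to $\Omega(e(G))$. This conjecture contains that of Erd\H{o}s and McKay.

Later progress concentrated on Ramsey graphs. For these, Narayanan, Sahasrabudhe and Tomon \cite{NST} proved $|\Phi(G)|\ge n^{2-o(1)}$, and Kwan and Sudakov \cite{KS} proved $|\Phi(G)|=\Omega(n^2)$. Kwan and Sudakov also proposed a weakening of the Alon--Krivelevich--Sudakov conjecture, which asks only for $|\Phi(G)|=\Omega(e(G))$ \cite[Section 5]{KS}. In 2022, Kwan, Sah, Sauermann and Sawhney \cite{KSSS} proved the Erd\H{o}s--McKay conjecture by showing that a large $C$-Ramsey graph attains every integer up to $(1-\eta)e(G)$. To our knowledge, both forms of the conjecture for $\hom(G)\le n/4$ have remained open.

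\subsection{Our Results}
We prove the conjecture in its strong form.

\begin{thm}\label{main1}
For every $\delta>0$ there is $c>0$ such that the following holds. If $G$ has $n$ vertices and $\hom(G)\le(\frac13-\delta)n$, then $\Phi(G)$ contains every integer $x$ with $0\le x\le c\,e(G)$.
\end{thm}

An elementary example shows that $\frac13$ cannot be increased. Two disjoint copies of $K_k$ together with $k-2$ isolated vertices have $\hom(G)=(n+2)/3$, and $5\notin\Phi(G)$. Under a stronger linear bound we reach almost to $e(G)$.

\begin{thm}\label{main2}
For every $\eta>0$ there is $\delta>0$ such that the following holds. If $G$ has $n$ vertices and $\hom(G)\le\delta n$, then $\Phi(G)$ contains every integer $x$ with $0\le x\le(1-\eta)e(G)$.
\end{thm}

This is \cite[Theorem 1.1]{KSSS} with $C\log n$ replaced by $\delta n$. Our proof does not use the results of \cite{KSSS}, and it does not recover their sharp estimates for point probabilities.

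Our starting point is Berkowitz's local limit theorem for triangles \cite{Ber16}. He controls the characteristic function of a polynomial by revealing all variables outside a well chosen small set, on which the nonlinear part is too small to matter. We apply this to the number of edges $f$ in a random vertex subset. We reveal everything outside a small set, and also the linear part of $f$ on that set. What remains is too small to move $f$ appreciably, yet it nearly equidistributes $f$ to all small moduli. This yields a local limit estimate which says that if $x\notin\Phi(G)$, then $f$ is very unlikely to be close to $x$. We contradict this by moving $f$ across $x$ in small steps.

The argument needs the neighborhoods in $G$ to be varied. If they are not, then $G$ is a blow-up of a bounded pattern with a sparse set of pairs altered. When there are many altered pairs, we find a restriction on which $f$ is exactly linear with coefficients of our choice. When there are few, we use explicit constructions, and here the constant $\frac13$ appears.

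Several other ingredients come from earlier work. The Fourier approach to $\Phi(G)$ through a robust rank condition is from \cite{KSSS}, and combining coarse vertex additions with finer swaps is from \cite{NST,KS}. Our decoupling step is that of \cite{CTV,Ber18}. The frequency estimates use standard devices from Hal\'asz's method \cite{Hal} and the circle method \cite{Vau}. Relatives of Lemma \ref{structure} appear in \cite{AB,JKLY}, and the discrepancy argument in Lemma \ref{interpolate} goes back to \cite{ESp}.

\subsection{Organization of this Paper}
Section \ref{prelim} fixes notation. In Section \ref{mainsec} we state four propositions and deduce both theorems from them. Section \ref{properties} proves basic facts about separating tuples and patterns. Section \ref{charsec} contains the characteristic function estimates, which Section \ref{richsec} applies to graphs with varied neighborhoods. Section \ref{noisesec} treats the remaining graphs.

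\section{Preliminaries and Notation}\label{prelim}
Throughout we fix the constants
$$\eps=10^{-3},\qquad\beta=10^{-5},\qquad\alpha=10^{-6},\qquad K=10^5,\qquad K_1=3\cdot2^{K+2^K}.$$

\subsection{Some Graph Notation}
The graph $G$ has vertex set $V$, $n$ vertices and adjacency matrix $A$. We write $e(S)$ for the number of edges inside $S$. Vectors indexed by a subset of $V$ are extended by zero.

\begin{define}
A tuple $(v_1,\dots,v_k)$ of vertices is \emph{$T$-separating in $Y$} if for each $l\le k$ there are \emph{witness sets} $P_l,P_l'\subset Y$, each of size at least $T$, with the following properties. The vertex $v_l$ is adjacent to all of $P_l$ and none of $P_l'$, and each of $v_1,\dots,v_{l-1}$ is adjacent to all or none of $P_l\cup P_l'$. The graph $G$ is \emph{$\tau$-rich} if it has at least $\tau n$ disjoint $K$-tuples which are $\tau n$-separating in $V$.
\end{define}

\subsection{Patterns and Noise}
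Suppose a set $U\subset V$ is partitioned into classes. A \emph{pattern} is a symmetric $0/1$ matrix $M$ indexed by the classes. A class $P$ is \emph{looped} if $M_{PP}=1$, and distinct classes $P,Q$ are \emph{adjacent} if $M_{PQ}=1$. Distinct vertices $u\in P$, $v\in Q$ form a \emph{noise edge} if $A_{uv}\ne M_{PQ}$, and its sign is $A_{uv}-M_{PQ}$. A graph with no noise edges is a \emph{blow-up} of $M$; its classes may be empty. Merging classes with equal rows does not change the noise.

\begin{define}
A pair $(S,U)$ of disjoint vertex sets is \emph{$(N,\rho,D)$-admissible} if $|S\cup U|\le N$, $1\le D\le N^{1-\alpha}$, $\rho\ge(\log N)^{-3}$, and $U$ has a partition into at most $K_1$ classes and a pattern such that
\begin{enumerate}
\item the noise graph on $U$ has maximum degree at most $D$ and at least $\rho ND$ edges;
\item for two vertices in the same class, the numbers of neighbors in $S$ differ by at most $N^{1-\alpha}$.
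\end{enumerate}
When $U$ is understood, we write $\mu(S):=e(S\cup U)-e(S)$.
\end{define}

\subsection{Ingredients for the Proof}
Let $\chi(t):=e^{2\pi it}$. For a real number or vector $w$, let $\|w\|$ be its Euclidean distance to the nearest integer point. Since $|\cos\pi t|\le e^{-2\|t\|^2}$, a uniformly random $0/1$ vector $\xi$ satisfies
\begin{equation}\label{bern}
|\E\chi(w\cdot\xi)|\le e^{-2\|w\|^2}.
\end{equation}
Let $\xi,\zeta$ be any independent random vectors, $\zeta'$ an independent copy of $\zeta$, and $g_1,g_2$ functions bounded by $1$ in modulus. Cauchy--Schwarz gives
\begin{equation}\label{decouple}
\left|\E g_1(\xi)g_2(\zeta)\chi(\theta\,\xi^TA\zeta)\right|^2\le\E_{\zeta,\zeta'}\Big|\E_\xi\chi\big(\theta\,\xi^TA(\zeta-\zeta')\big)\Big|.
\end{equation}

We use Ramsey's theorem, its bipartite version, Chernoff bounds, and the following results. Here $\sigma$ is a uniformly random $\pm1$ vector and $g\neq0$ is a real vector.
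\begin{itemize}
\item (Berry--Esseen \cite{Pet}) The distribution function of $g\cdot\sigma/\|g\|_2$ differs from the standard normal one by at most $\|g\|_\infty/\|g\|_2$.
\item (Hypercontractivity \cite[Chapter 9]{OD}) If $h$ has degree at most $2$, then $\Pr[|h(\sigma)|>t(\E h^2)^{1/2}]\le e^{-\Omega(t)}$ for large $t$.
\item (Khintchine's inequality \cite{Sza}) $\E|g\cdot\sigma|\ge\|g\|_2/\sqrt2$.
\item (Gauss) Every nonnegative integer has the form $\binom a2+\binom b2+\binom c2$. Equivalently, every positive integer congruent to $3$ modulo $8$ is a sum of three odd squares.
\end{itemize}

\section{Main Results}\label{mainsec}
\subsection{The Dichotomy and Its Cases}
The statements in this subsection are proved in Sections \ref{properties}--\ref{noisesec}.

\begin{lem}\label{structure}
Suppose $\tau n\ge1$ and $G$ is not $\tau$-rich. After removing at most $K_1\tau n$ vertices, the rest can be partitioned into at most $K_1$ classes, with a pattern whose noise graph has maximum degree at most $K_1\tau n$.
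\end{lem}

In particular, two vertices in the same class have, up to $3K_1\tau n$, the same number of neighbors in any set containing neither of them.

\begin{prop}[Rich graphs]\label{rich}
(a) Let $\eta>0$ and let $x$ be an integer which is large in terms of $\eta$. If $G$ is $x^{-\beta}$-rich and $x\le(1-\eta)e(G)$, then $x\in\Phi(G)$.

(b) For a fixed integer $x\ge 1$ and fixed $\tau>0$, every sufficiently large $\tau$-rich graph has $x\in\Phi(G)$.
\end{prop}

\begin{prop}[Little noise]\label{low}
Let $0<\delta<\frac1{10}$ and $\gamma=\delta/(10K_1)$. The following holds for all sufficiently small $\kappa>0$. Let $\hom(G)\le(\frac13-\delta)n$ and let $x$ be an integer with $1\le x\le\kappa^2n^2$. Suppose at least $(1-\delta/4)n$ vertices are partitioned into at most $K_1$ classes of size at least $\gamma n/2$, with a nonzero pattern and maximum noise degree at most $\kappa n/\sqrt x$. Then $x\in\Phi(G)$.
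\end{prop}

\begin{prop}[Much noise, nonzero pattern]\label{dense}
Fix $a>0$, let $C$ be large in terms of $a$, and let the integer $x$ be large in terms of $a$ and $C$. Suppose $(\varnothing,U)$ is $(C\sqrt x,a/j^2,D)$-admissible, where $j\ge1$ and $D\ge aC2^j$. Suppose $M_{PQ}=1$ for two classes $P,Q$, possibly equal, of size at least $4\sqrt x$. Then $x\in\Phi(G)$.
\end{prop}

\begin{prop}[Much noise, small degrees]\label{sparse}
Fix $0<\eta<\frac12$ and let $N$ be large. Suppose $(S,U)$ is $(N,\rho,D)$-admissible and each vertex of $U$ has at most $10^{-5}\eta^2\rho^{3/2}\sqrt D\,N$ neighbors in $S\cup U$. Then $\Phi(G)$ contains every integer between $e(S)+\eta\mu(S)$ and $e(S)+(1-\eta)\mu(S)$.
\end{prop}

\subsection{Choosing a Scale}
Two simple lemmas produce admissible sets.

\begin{lem}\label{scale}
Given a graph, an integer $t\ge1$ and a real $D_1>0$, we can delete at most $t$ vertices so that one of the following holds in what remains.
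\begin{enumerate}
\item[(i)] The maximum degree is at most $D_1$.
\item[(ii)] For some integer $j\ge1$ and $D=2^jD_1$, the maximum degree lies in $(D/2,D]$ and there are at least $tD/(4j^2)$ edges.
\end{enumerate}
\end{lem}
\begin{proof}
Delete a vertex of maximum degree $t$ times. If (i) never occurs, then since $\sum_j1/(2j^2)<1$, there is a $j$ for which at least $t/(2j^2)$ of the deletions have degree in $(2^{j-1}D_1,2^jD_1]$. Stop just before the first of these.
\end{proof}

\begin{lem}\label{sample}
Let a graph on at most $n$ vertices have maximum degree at most $D$ and $E_0\ge\rho nD$ edges. Let $1/D\le p\le1$, with $\rho pn$ sufficiently large. Then some induced subgraph has at most $2pn$ vertices, maximum degree at most $100pD$, and between $p^2E_0/3$ and $2p^2E_0$ edges. Given vertex sets $P,Q$ with $p|P|$ and $p|Q|$ sufficiently large, we may also keep at least a $p/3$ fraction of each.
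\end{lem}
\begin{proof}
Keep each vertex independently with probability $p$. The number of edges has mean $p^2E_0$ and variance at most $3pD\cdot p^2E_0$. By Chebyshev's inequality, with probability $1-o(1)$ we keep at most $2pn$ vertices, and the numbers of edges and of vertices in $P$ and $Q$ are asymptotic to their means. Now delete the vertices of degree above $100pD$. By Markov's inequality, a sampled vertex is lost with conditional probability at most $1/100$, and a sampled edge with conditional probability at most $2/99$. So with probability at least $3/4$, each of the three counts drops by at most half its mean.
\end{proof}

Note that $p^2E_0/3\ge(\rho/600)(2pn)(100pD)$.

\subsection{Proof of Theorem \ref{main1}}
Assume $\delta<\frac1{10}$, and take $\gamma$ and $\kappa\le\frac1{10}$ as in Proposition \ref{low}. Choose $x_0$ large in terms of $\delta$, and then $c$ small in terms of $\delta$ and $x_0$. Let $1\le x\le c\,e(G)$ and $m=\sqrt x$, so that $m\le\sqrt c\,n$. Put $\tau=x^{-\beta}$ if $x\ge x_0$, and $\tau=\kappa/(K_1x_0)$ otherwise. By Proposition \ref{rich} we may assume that $G$ is not $\tau$-rich.

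Apply Lemma \ref{structure}, discard the classes smaller than $\gamma n$, and let $M$ be the pattern on the others. Apply Lemma \ref{scale} to their noise graph, with $t=\lfloor\gamma n/2\rfloor$ and
$$D_1=\begin{cases}\kappa n/m&\text{if }M\ne0,\\ \max(\frac12,\kappa n/x)&\text{if }M=0.\end{cases}$$
The remaining set $U$ has at least $(1-\delta/4)n$ vertices, with at least $\gamma n/2$ in each class.

Suppose (i) holds. If $M\ne0$ we use Proposition \ref{low}. If $M=0$, the noise graph is $G[U]$. It has an edge, so $D_1=\kappa n/x$. Every set of $n/3$ vertices spans an edge, so we can greedily choose an induced matching with $x$ edges: the choices exclude at most $2xD_1=2\kappa n$ vertices.

Now suppose (ii) holds. Then $D\le2K_1\tau n$, which forces $x\ge x_0$ and $j=O(\log x)$. The set $U$ has at least $\rho nD$ noise edges, where $\rho=\gamma/(10j^2)$. In each case below the parameter $N$ lies between $m$ and $x^2$. The numerical conditions for admissibility then follow from $\tau\le N^{-\beta/2}$ and $j=O(\log N)$.

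\medskip\noindent\emph{Case 1: $M\ne0$.} Put $a=\min(\gamma/6000,\kappa)$, and let $C$ be large in terms of $\delta$. Apply Lemma \ref{sample} to the noise graph with $p=Cm/(2n)$ and classes $P,Q$ satisfying $M_{PQ}=1$. We obtain $U'$ such that $(\varnothing,U')$ is $(Cm,a/j^2,50\kappa C2^j)$-admissible. It has at least $\gamma Cm/12\ge4m$ vertices in each of $P$ and $Q$. Proposition \ref{dense} applies.

\medskip\noindent\emph{Case 2: $M=0$ and $e(U)\ge6x$.} Apply Lemma \ref{sample} with $p=\max(\sqrt{6x/e(U)},1/D)$. Since $e(U)/D^2\le n/D\le x/\kappa$, we have $6x\le p^2e(U)\le x/\kappa$. The resulting set $U'$ therefore has $2x\le e(U')\le2x/\kappa$. Also $\rho pn\le p^2e(U)\le(pn)^2$, so $N=2pn$ lies in $[m,x^2]$. Thus $(\varnothing,U')$ is $(N,\rho/600,100pD)$-admissible. All degrees in $G[U']$ are at most $N^{1-\alpha}$, so Proposition \ref{sparse} applies with $\eta=\kappa/2$.

\medskip\noindent\emph{Case 3: $M=0$ and $e(U)<6x$.} Since $D\ge2^{j-1}$, we have $e(U)\ge\gamma n/30$, and $\rho^{3/2}\sqrt D$ is bounded below in terms of $\delta$. In particular $n\le x^2$, and $(S,U)$ is $(n,\rho,D)$-admissible for every $S\subset V\setminus U$. Put $\eta=\gamma/200$. Choose $0<c_1\le\eta$, depending only on $\delta$, with $2c_1\le10^{-5}\eta^2\rho^{3/2}\sqrt D$.

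By averaging, some $R\subset V\setminus U$ with $|R|\le c_1n$ has $e(R\cup U)\ge c_1^2e(G)/2\ge2x$. Starting from $S=\varnothing$, add vertices of $R$ one at a time until $e(S)+\mu(S)/2\ge x$. We claim that $e(S)+\eta\mu(S)\le x$. For $S=\varnothing$ this follows from $e(U)<6x$. Otherwise the preceding set $S'$ has $\mu(S')\ge\gamma n/30$, and so
$$e(S)+\eta\mu(S)\le e(S')+c_1n+\eta\mu(S')+\eta n\le e(S')+\mu(S')/2<x.$$
Each vertex of $U$ has at most $c_1n+D\le2c_1n$ neighbors in $S\cup U$. Proposition \ref{sparse} gives $x\in\Phi(G)$.\qed

\subsection{Proof of Theorem \ref{main2}}
Let $c$ be the constant of Theorem \ref{main1} for graphs with $\hom(G)\le n/4$. We may assume $\eta\le\min(c,\frac13)$ and $x\ge c\,e(G)\ge cn/2$. Since $n\ge1/\delta$, both $n$ and $x$ are large, and $n\le x^2$. By Proposition \ref{rich}(a) we may assume that $G$ is not $x^{-\beta}$-rich.

Apply Lemma \ref{structure}, and then apply Lemma \ref{scale} to the noise graph with $t=\lfloor n/3\rfloor$ and $D_1=1/(4K_1\delta)$. In case (i), some class would contain a homogeneous set of size at least $n/(2K_1(D_1+1))>\delta n$. So (ii) holds. If $U$ is the remaining set, then $(S,U)$ is $(n,\rho,D)$-admissible with $\rho=1/(16j^2)$ for every $S\subset V\setminus U$. For small $\delta$ we have $10^{-5}\eta^2\rho^{3/2}\sqrt D\ge1$, so the degree condition of Proposition \ref{sparse} is automatic.

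We also have $\mu(S)\ge e(U)\ge\rho nD/2\ge3n$. Indeed, classes of size less than $2D+1$ meet only $O(D^2)=o(\rho nD)$ noise edges. For larger classes with $M_{PQ}=1$, each vertex of $P$ has at least $D$ neighbors in $Q$, so edges outnumber noise edges. If $M_{PQ}=0$, the noise edges are themselves edges.

Grow $S$ from $\varnothing$ until $e(S)+(1-\eta)\mu(S)\ge x$, which happens by the time $S=V\setminus U$. If $S=\varnothing$, then $\eta\mu(S)\le c\,e(G)\le x$. Otherwise the preceding set $S'$ gives
$$e(S)+\eta\mu(S)\le e(S')+\eta\mu(S')+n\le e(S')+(1-\eta)\mu(S')<x.$$
Proposition \ref{sparse} completes the proof.\qed

\section{Properties of Separating Tuples and Patterns}\label{properties}
\subsection{Separating Tuples}
\begin{lem}\label{separate}
Let $I$ be a $K$-tuple which is $T$-separating in $Y$, and let $A_I$ be the $I\times Y$ submatrix of $A$.
\begin{enumerate}
\item[(a)] For $q\ge2$ and nonzero $k\in(\Z/q\Z)^K$, the vector $k^TA_I$ has at least $T$ nonzero entries.
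\item[(b)] If $\zeta\in\{0,1\}^Y$ is uniform, then $A_I\zeta$ takes each value with probability $O(T^{-K/2})$.
\end{enumerate}
\end{lem}
\begin{proof}
For a vector $k$ and vertices $y\in P_l$, $y'\in P_l'$, we have
$$(k^TA_I)_y-(k^TA_I)_{y'}=k_l+\sum_{i>l}s_ik_i\qquad\text{with }s_i\in\{0,\pm1\}.$$
For (a), take the last $l$ with $k_l\ne0$. Then $k^TA_I$ is nonzero on all of $P_l$ or on all of $P_l'$.

For (b), let $k$ be real and $\Delta=\|k^TA_I\|$. We can choose $y$ and $y'$ whose entries are within $\Delta/\sqrt T$ of integers. Hence $\|k_l\|\le2\Delta/\sqrt T+\sum_{i>l}\|k_i\|$, and so $\max_l\|k_l\|\le2^K\Delta/\sqrt T$. By Fourier inversion and \eqref{bern}, each point probability is at most
$$\int_{[0,1]^K}\exp\big(-2\cdot4^{-K}T\max_l\|k_l\|^2\big)\,dk=O(T^{-K/2}).\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{structure}]
Remove a maximal family of disjoint $\tau n$-separating $K$-tuples. Among the remaining vertices take a longest $\tau n$-separating tuple, possibly empty. It has fewer than $K$ entries, and adjacency to it divides the remaining vertices into at most $2^K$ cells. The tuple cannot be extended. So for each remaining vertex $v$ and each cell, there is a bit which equals $A_{vy}$ for all but fewer than $\tau n$ vertices $y$ of the cell.

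Classify the vertices by their cell and their vector of bits, and remove the classes of size at most $2\tau n$. Let $M_{PQ}$ be the bit that $P$ assigns to the cell containing $Q$. More than half of the entries of $A$ on $P\times Q$ equal $M_{PQ}$, so $M$ is symmetric. There are at most $2^{K+2^K}$ classes, the noise degrees are at most $2^K\tau n$, and at most $K_1\tau n$ vertices were removed.
\end{proof}

\subsection{Universal Patterns}
Call a pattern \emph{universal} if every integer $x\ge1$ is the number of edges in some blow-up of it with at most $C_1\sqrt x$ vertices. Here $C_1$ is a large absolute constant.

\begin{lem}\label{pattern}
If a pattern with distinct rows is not universal, then:
\begin{enumerate}
\item[(i)] it has at most two looped classes, and they are not adjacent;
\item[(ii)] whenever two unlooped classes are adjacent, every looped class is adjacent to both;
\item[(iii)] every blow-up of it is a union of three homogeneous sets.
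\end{enumerate}
\end{lem}
\begin{proof}
Suppose two looped classes are adjacent. Some third class is adjacent to exactly one of them. One vertex of that class and a $k$-clique split between the two give $\binom k2+j$ edges for any $0\le j\le k$, so the pattern is universal. Three pairwise nonadjacent looped classes give universality by Gauss's theorem. This proves (i).

Each configuration below has an unlooped class adjacent to another class. Stars then account for bounded $x$, so we take $x$ large.

Suppose $P,P'$ are unlooped and adjacent, and $Q$ is looped and not adjacent to $P'$. Taking $a,b,k$ vertices from $P,P',Q$ gives $ab+M_{PQ}ak+\binom k2$ edges. Let $a$ be a power of two in $(\sqrt x/4,\sqrt x/2]$. The numbers $\binom k2$ with $1\le k\le a$ are distinct modulo $a$, because in $(k-k')(k+k'-1)$ one factor is odd and both are smaller than $2a$. Choose $k$ with $\binom k2\equiv x\pmod a$ and solve for $b$, which is nonnegative and $O(\sqrt x)$. This proves (ii).

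Next suppose that two nonadjacent unlooped classes $P,P'$ are both adjacent to $Q$. Let $F$ consist of $b=\lfloor\sqrt x/2\rfloor$ vertices of $Q$ and one vertex from a class which distinguishes $P$ from $P'$. The vertices of $P\cup P'$ are independent, and have $b$ or $b+1$ neighbors in $F$ according to their class. Since $x-e(F)=ab+j$ with $0\le j<b\le a=O(\sqrt x)$, the pattern is universal.

Thus the unlooped classes form disjoint cliques in the pattern. Let $t\le2$ be the number of looped classes. If (iii) fails, there are $4-t$ pairwise adjacent unlooped classes, and by (ii) they are adjacent to all looped classes. We show that each value of $t$ gives universality.

If $t=0$, let $k$ be the least positive odd integer with $3k^2>8x$. Write $3k^2-8x=u^2+v^2+w^2$ with $u,v,w$ odd and $O(\sqrt k)$, choosing the sign of $u$ so that $4\mid k+u+v+w$. Use the four class sizes $(k\pm u\pm v\pm w)/4$ with an even number of minus signs. They give $(3k^2-u^2-v^2-w^2)/8=x$ edges.

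If $t=1$, a blow-up on $k$ vertices with $a,b,c$ vertices in the unlooped classes has $\binom k2-\binom a2-\binom b2-\binom c2$ edges. Take the least $k$ with $\binom k2\ge x$ and apply Gauss's theorem, which gives $a,b,c=O(\sqrt k)$.

If $t=2$, take $k+i+y$ and $k+i-y$ vertices from the unlooped classes, and $k-i+y+1$ and $k-i-y$ from the looped ones. This gives $6k^2+2k-2i(i-1)+y$ edges. For the least $k$ with $6k^2+2k\ge x$, we can reach $x$ with $i,y=O(\sqrt k)$.
\end{proof}

\section{Estimating the Characteristic Function}\label{charsec}
\subsection{Main Results of the Section}
In this section $n$ is large, and
$$T=\lfloor n^{1-2\eps}\rfloor,\qquad Q=n^{3\eps},\qquad u=\lfloor n^{9\eps}\rfloor,\qquad W=n^{1/2+10\eps}.$$
Let $X,Y,B\subset V$ be disjoint, where $X$ is the union of $T$ disjoint $K$-tuples, each $T$-separating in $Y$. Let $f$ be the number of edges in the union of $B$ and a uniformly random subset of $X\cup Y$. Put $\varphi(\theta):=\E\chi(\theta f)$.

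\begin{thm}\label{local}
For every integer $x$,
$$\Pr[f=x]\ge\frac1{24W}\Pr[|f-x|\le W]-n^{-1.95}.$$
\end{thm}

Let $\mathcal F\subset\R/\Z$ be the set of fractions with denominator at most $Q$. The first lemma treats frequencies away from $\mathcal F$.

\begin{lem}\label{minor}
If $\|\theta-r\|>n^{-1+6\eps}$ for all $r\in\mathcal F$, then $|\varphi(\theta)|\le n^{-10}$.
\end{lem}

For the fractions themselves we use a restriction. Let $X_0$ be the union of $u$ of the tuples. Form $Y_0\subset Y$ by taking $u$ vertices from each of their witness sets, so that $|X_0\cup Y_0|=O(u^2)$. Reveal the random set outside $X_0\cup Y_0$, and let $\xi,\zeta$ be its indicator vectors on $X_0,Y_0$. Then
\begin{equation}\label{restricted}
f=f_0+L_1\cdot\xi+L_2\cdot\zeta+\tfrac12(\xi+\zeta)^TA(\xi+\zeta),
\end{equation}
where $f_0,L_1,L_2$ are known, and $L_1,L_2$ have integer entries in $[0,n]$. Next reveal $L_1\cdot\xi$ and $L_2\cdot\zeta$. Call the revelation \emph{typical} if each of these two values had conditional probability at least $n^{-10}$. A revelation is typical with probability at least $1-n^{-7}$. Given the revelation, $\xi$ and $\zeta$ are independent and $f$ lies in an interval of length $O(u^4)$.

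\begin{lem}\label{major}
Given a typical revelation, $|\E\chi(af/q)|\le q^{-3}$ whenever $2\le q\le Q$ and $\gcd(a,q)=1$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\lambda=e^{-1/W}$, and for $t\in\Z$ let $\psi(t)=\frac{1-\lambda}{1+\lambda}\lambda^{|t|}$. Its Fourier transform is
$$\hat\psi(\theta)=\frac{(1-\lambda)^2}{(1-\lambda)^2+4\lambda\sin^2\pi\theta}.$$
Thus $1-\hat\psi(\theta)=O(W^2\|\theta\|^2)$ and $\hat\psi(\theta)=O(W^{-2}\|\theta\|^{-2})$. Define the real function $\Psi(t)=\psi(t)\sum_{r\in\mathcal F}\chi(rt)$. By Fourier inversion,
$$\Pr[f=x]-\E\Psi(f-x)=\int_0^1\Big(1-\sum_{r\in\mathcal F}\hat\psi(\theta-r)\Big)\chi(-\theta x)\varphi(\theta)\,d\theta.$$
The frequencies in Lemma \ref{minor} contribute $O(Q^2n^{-10})$. The others have measure $O(n^{-1+12\eps})$. Points of $\mathcal F$ are at least $Q^{-2}$ apart, so at these frequencies the bracket is $O(W^2n^{-2+12\eps}+Q^6W^{-2})=O(n^{-1+32\eps})$. The integral is therefore $O(n^{-2+44\eps})$.

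Given a typical revelation, $\psi(f-x)$ is constant up to a factor $1+O(u^4/W)$. By Lemma \ref{major}, the conditional expectations satisfy
$$\E\Psi(f-x)\ge\Big(1-\sum_{q\ge2}q^{-2}-O(Q^2u^4/W)\Big)\E\psi(f-x)\ge\tfrac14\E\psi(f-x).$$
The other revelations contribute $O(Q^2n^{-7})$. Finally, $\psi(t)\ge1/(6W)$ for $|t|\le W$.
\end{proof}

\subsection{Bounds Away from the Fractions}
\begin{proof}[Proof of Lemma \ref{minor}]
Let $z$ be the difference of two independent uniform vectors in $\{0,1\}^Y$. By \eqref{bern} and \eqref{decouple},
$$|\varphi(\theta)|^2\le\E\exp\big(-2\|\theta(Az)_X\|^2\big).$$
Put $H=\sqrt n\log n$ and $\Delta=2\log n/\sqrt T$. With probability $1-n^{-\omega(1)}$, all entries of $Az$ lie in $[-H,H]$. If $\|\theta(Az)_X\|\le\log n$, then at least half of the tuples have $\|\theta(Az)_v\|\le\Delta$ at all their vertices. Let $R$ be the number of integers $h\in[-H,H]$ with $\|\theta h\|\le\Delta$. Markov's inequality and Lemma \ref{separate}(b) give
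$$|\varphi(\theta)|^2\le O\big((R/\sqrt T)^K\big)+n^{-\omega(1)}.$$
This suffices if $R\le n^{1/2-2\eps}$.

Suppose $R$ is larger. Two of the integers counted by $R$ then differ by some positive $q\le n^{2\eps+o(1)}$, and $d:=\|q\theta\|\le2\Delta$. Assume $d>0$. As $h$ runs through a residue class modulo $q$ in $[-H,H]$, the point $\theta h$ moves around $\R/\Z$ in steps of length $d$, through a total distance of at most $4H\Delta/q$. It passes through $[-\Delta,\Delta]$ at most $4H\Delta/q+2$ times, with at most $4\Delta/d$ points on each pass. Hence $R\le(4H\Delta+2q)\,4\Delta/d$, which gives $d\le n^{-1+5\eps+o(1)}$. This bound also holds if $d=0$, and it contradicts the hypothesis on $\theta$.
\end{proof}

\subsection{Bounds at the Fractions}
Fix a typical revelation and $2\le q\le Q$. All probabilities below are conditional on the revelation. Call a vector $b$ over $\Z/q\Z$ \emph{resonant for $L$} if $\|b/q+tL\|\le\log n$ for some $t\in[0,1]$. Write the indicator of $L_1\cdot\xi=\ell$ as $\int_0^1\chi(t(L_1\cdot\xi-\ell))\,dt$. Then \eqref{bern} shows that
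\begin{equation}\label{nonres}
|\E\chi(b\cdot\xi/q)|\le n^{10}e^{-2\log^2n}=n^{-\omega(1)}\quad\text{if $b$ is not resonant for }L_1.
\end{equation}
The same holds for $\zeta$ and $L_2$. Put $s=3000$. The next two claims say that one linear form has few resonances.

\begin{claim}\label{relation}
Let $L\in\{L_1,L_2\}$. If $b_1,\dots,b_s$ are resonant for $L$, then there are integers $c_1,\dots,c_s$ with greatest common divisor $1$ such that $\sum_jc_jb_j$ has fewer than $u/2$ nonzero entries.
\end{claim}

\begin{claim}\label{subgroup}
Let $I$ be a tuple of $X_0$, and $A_I$ the $I\times Y_0$ submatrix of $A$. Let $\mathcal H\le(\Z/q\Z)^K$ be generated by the vectors $k$ for which $k^TA_I$ is resonant for $L_2$. Then $|\mathcal H|\le q^s$.
\end{claim}

\begin{proof}[Proof of Lemma \ref{major}]
Let $p$ be the probability that $a(A(\zeta-\zeta'))_{X_0}$ is resonant for $L_1$. By \eqref{decouple}, \eqref{restricted} and \eqref{nonres}, we have $|\E\chi(af/q)|^2\le p+n^{-\omega(1)}$. It suffices to show that $p\le q^{-7}$.

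Let $z_1,\dots,z_s$ be independent copies of $\zeta-\zeta'$. If all of them give resonant vectors, Claim \ref{relation} supplies $c$ such that $A\sum_jc_jz_j$ vanishes modulo $q$ on at least half of the $u$ tuples. For a fixed $c$ with greatest common divisor $1$ and a fixed tuple $I$,
$$\Pr\Big[A_I\sum_jc_jz_j\equiv0\Big]=q^{-K}\sum_{k\in(\Z/q\Z)^K}\prod_{j=1}^s\big|\E\chi(c_jk^TA_I\zeta/q)\big|^2\le q^{s-K}+n^{-\omega(1)}.$$
Indeed, if $k\notin\mathcal H$ then $c_jk\notin\mathcal H$ for some $j$, and \eqref{nonres} applies to that factor. There are at most $q^s$ choices of $c$ modulo $q$. Markov's inequality now gives $p^s\le2q^s(q^{s-K}+n^{-\omega(1)})\le q^{-7s}$.
\end{proof}

\subsubsection{Proof of Claims \ref{relation} and \ref{subgroup}}
\begin{proof}[Proof of Claim \ref{relation}]
Let $t_j$ witness the resonance of $b_j$, and put $R=\lceil n^\eps\rceil$. Two of the $(R+1)^s$ sums $\sum_ja_jt_j$ with $a_j\in\{0,\dots,R\}$ are within $n^{-2}$ of each other. Subtract them and divide by the greatest common divisor. This gives $c$ with $|c_j|\le R$ and $|\sum_jc_jt_j|\le n^{-2}$. Since $\|L\|_2\le n^{3/2}$, we get $\|\sum_jc_jb_j/q\|\le sR\log n+1$. Each nonzero entry contributes at least $q^{-2}$ to the square of the left side. So there are at most $n^{8\eps+o(1)}<u/2$ such entries.
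\end{proof}

\begin{proof}[Proof of Claim \ref{subgroup}]
By Claim \ref{relation} and Lemma \ref{separate}(a), any $s$ of the generators satisfy a relation $\sum_jc_jk_j=0$ with $\gcd(c_1,\dots,c_s)=1$. Hence $\mathcal H/\ell\mathcal H$ has dimension less than $s$ for every prime $\ell$. By the structure theorem for finite abelian groups, $\mathcal H$ is generated by fewer than $s$ elements, each of order dividing $q$.
\end{proof}

\section{Rich Graphs}\label{richsec}
\subsection{Crossing the Target}
\begin{lem}\label{cross}
Let $n$ be large, and suppose $U\subset V$ contains at least $n^{1-\eps}$ disjoint $K$-tuples which are $n^{1-\eps}$-separating in $U$. Then $\Phi(G)$ contains every integer $x$ with $e(U)\le x\le e(V\setminus U)$.
\end{lem}

For $g\in[0,n]^V$, call a sign vector $\sigma$ on a subset of $V$ \emph{balanced for $g$} if
$$|g\cdot\sigma|\le n^{1+\eps},\qquad|\sigma^TA\sigma|\le n^{1+\eps},\qquad\|A\sigma\|_\infty\le n^{1/2+\eps}.$$
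A uniform sign vector is balanced with probability at least $n^{-1/2}$. To see this, let $v\le n^{3/2}$ be the standard deviation of $g\cdot\sigma$. The first condition has probability $\Omega(n^{\eps-1/2})$, by Chebyshev if $v\le n^{1+\eps}/2$ and by Berry--Esseen otherwise. The other two fail with probability $n^{-\omega(1)}$ by hypercontractivity.

\begin{proof}[Proof of Lemma \ref{cross}]
Suppose $x\notin\Phi(G)$. Let $F(p)=\frac12p^TAp$, so that $F(\one_S)=e(S)$ and
\begin{equation}\label{taylor}
F(p+d)=F(p)+d^TAp+F(d),\qquad F(p+\tfrac d2)-F(p-\tfrac d2)=d^TAp.
\end{equation}
Adding vertices one at a time, we find $S\subset V\setminus U$ such that $p=\one_S+\frac12\one_U$ has $|F(p)-x|\le n$. Put $g=Ap$.

\medskip\noindent\emph{Dividing $U$.} Take $T$ and $W$ as in Section \ref{charsec}. Let $X$ and $X'$ be disjoint sets, each a union of $T$ tuples. Let $R$ consist of $\lfloor n^{14\eps}\rfloor$ vertices from other tuples, so that $g_v\ge n^{1-\eps}/2$ for $v\in R$. From the rest of $U$ choose at random $J=\lfloor n^{1/2+3\eps}\rfloor$ disjoint blocks $Y_1,\dots,Y_J$ of size $b=\lfloor n^{3\eps}\rfloor$. By the Chernoff bound we may assume that each tuple of $X'$ is $n^\eps$-separating in each block. Let $Y$ be what remains of $U$. We have removed $o(n^{1-\eps})$ vertices, so the tuples of $X$ are $T$-separating in $Y$.

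\medskip\noindent\emph{Finding small steps.} Let $\sigma$ be a uniform sign vector on $X'$. Independently, let $z_i$ be the difference of two independent uniform vectors in $\{0,1\}^{Y_i}$. The function $y\mapsto g\cdot y$ takes at most $2bn+1$ values on $\{0,1\}^{Y_i}$, so $\Pr[g\cdot z_i=0]\ge n^{-2}$. Let $\mathcal B$ be the event that $\sigma$ is balanced for $g$, and put $\theta=n^{-1/2+2\eps}$. By \eqref{decouple},
$$\left|\E\one_{\mathcal B}\one_{g\cdot z_i=0}\,\chi(\theta\sigma^TAz_i)\right|^2\le\E\prod_{v\in X'}\big|\cos\big(2\pi\theta(A(z_i-z_i'))_v\big)\big|=O(n^{-50}).$$
For the last step, Lemma \ref{separate}(b) and Markov's inequality show that $A(z_i-z_i')$ is nonzero on at least $T/2$ tuples, except with probability $O(n^{-\eps K/2})$. Its entries are integers of size at most $2b$, so the product is then $\exp(-\Omega(\theta^2T))=n^{-\omega(1)}$.

Now condition on $\mathcal B$ and on $g\cdot z_i=0$ for every $i$. Then $\E\chi(\theta\sigma^TAz_i)=o(1)$. Since $|1-\chi(t)|\le2\pi|t|$, we get $\E|\sigma^TAz_i|\ge1/(7\theta)$. As $J/(7\theta)\ge4n$, we can fix a balanced $\sigma$ and vectors $z_i\in\{0,\pm1\}^{Y_i}$, changing their signs if necessary, so that
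$$g\cdot z_i=0\text{ for all }i,\qquad z^TA\sigma\ge4n,\qquad\text{where }z:=\sum_iz_i.$$

Let $\sigma'$ be a uniform sign vector on $U\setminus(X'\cup R\cup\operatorname{supp}z)$, a set which contains $X\cup Y$. Let $\mathcal E$ be the event that $\sigma'$ is balanced for $A(p+\sigma/2)$ and $z^TA\sigma'\ge0$. By symmetry, $\Pr[\mathcal E]\ge n^{-1/2}/2$. On $\mathcal E$, the point $p'=p+(\sigma+\sigma')/2$ satisfies
\begin{equation}\label{good}
|F(p')-x|\le2n^{1+\eps},\quad|z_i^TAp'|\le n^{1/2+4\eps},\quad z^TAp'\ge2n,\quad(Ap')_v\ge\tfrac13n^{1-\eps}\ \ (v\in R).
\end{equation}

\medskip\noindent\emph{Crossing $x$.} Let $R_k$ be the first $k$ vertices of $R$. For $0\le k\le|R|$ and $0\le j\le J$, put
$$d_{k,j}=\one_{R_k}-\tfrac12\one_R+\sum_{i\le j}z_i-\tfrac12z,\qquad h(k,j)=F(p'+d_{k,j}).$$
Each $p'+d_{k,j}$ is a $0/1$ vector, and $\|d_{k,j}\|_1\le n^{1/2+6\eps}$. On $\mathcal E$, equations \eqref{taylor} and \eqref{good} give the following.
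\begin{itemize}
\item $h(0,0)<x<h(|R|,0)$. Indeed, the linear term from $R$ has size $\Omega(n^{1+13\eps})$, and all other contributions to $h-x$ are $O(n^{1+12\eps})$.
\item $|h(k,j)-h(k,j-1)|\le n^{1/2+4\eps}+bn^{1/2+6\eps}\le W$.
\item $h(k,J)-h(k,0)\ge2n-|R|Jb\ge n\ge h(k+1,0)-h(k,0)$.
\end{itemize}
Take the last $k$ with $h(k,0)\le x$. Then $h(k,J)>x$, so $|h(k,j)-x|\le W$ for some $j$.

On the other hand, fix $(k,j)$ and reveal $\sigma'$ outside $X\cup Y$. Since $x\notin\Phi(G)$, Theorem \ref{local} gives $\Pr[|h(k,j)-x|\le W]\le24n^{-1.44}$. There are $O(n^{0.517})$ pairs $(k,j)$. Thus $\Pr[\mathcal E]=O(n^{-0.9})$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{rich}}
(a) Assume $\eta\le\frac12$. Put $m=\sqrt x\le n$, $\tau=x^{-\beta}$ and $k=\lfloor\tau^3m\rfloor$. Let $U$ be the union of $k$ separating tuples and a random set of $k$ vertices. We may assume that $U$ contains at least $\tau k/2$ vertices of each witness set of these tuples. Clearly $e(U)\le x$.

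Richness gives $e(G)\ge\tau^2n^2/2$, so $U$ meets at most $(K+1)kn\le\eta\,e(G)$ edges. Hence $G-U$ has at least $x$ edges and density at least $\tau^2/2$. By averaging, some $R\subset V\setminus U$ of size $\min(\lceil3m/\tau\rceil,n-|U|)$ has $e(R)\ge x$. The graph $G[U\cup R]$ has $N$ vertices, where $m\le N\le4m/\tau$. Since $\tau k/2\ge\tau^5N/16\ge N^{1-\eps}$, Lemma \ref{cross} applies to it.

(b) Let $t$ be large in terms of $x$ and $\tau$. A random choice gives a set $Y$ of $t$ vertices in which at least half of the tuples are $\tau t/2$-separating. For large $n$, some $t$ of these tuples avoid $Y$ and have the same adjacency matrix to $Y$. They therefore have common witness sets in $Y$. Let $X_l$ be the set of their $l$th entries.

Shrink the witness sets so that they are disjoint. Ramsey's theorem and its bipartite version give subsets of all the $X_l$ and all the witness sets, each of size at least $C_1x$, which induce a blow-up. The rows of $X_1,\dots,X_K$ are distinct, since $X_l$ distinguishes $P_l$ from $P_l'$ and the earlier sets do not. Merge classes with equal rows. If some unlooped class has a neighbor, we find an induced star with $x$ edges. Otherwise there are at least $K-1$ looped classes, and the pattern is universal by Lemma \ref{pattern}.\qed

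\section{Blow-ups with Noise}\label{noisesec}
\subsection{Little Noise}
\begin{proof}[Proof of Proposition \ref{low}]
Merge classes with equal rows, and put $m=\sqrt x$ and $\nu=\delta/(100K_1^2)$. Call a pair of classes $(P,Q)$, possibly equal, \emph{noisy} if the noise between them contains a matching of more than $\nu n$ edges. Deleting a maximal noise matching for every other pair leaves a set $V'$ of at least $(1-\delta/2)n$ vertices, in which all noise edges belong to noisy pairs.

We will choose $O(m)$ vertices in all, with an absolute implied constant. For small $\kappa$, these vertices and their noise neighbors number at most $\nu n$. Call the other vertices \emph{available}. Thus at any time we can take a vertex from any class, or a noise edge from any noisy pair, with no noise to the earlier choices.

In particular we are done if $M$ is universal, so assume the conclusions of Lemma \ref{pattern}. By (iii) there is a noisy pair $(P,Q)$, as otherwise $\hom(G)\ge|V'|/3$. Up to exchanging $P$ and $Q$, we consider the following cases.

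\begin{enumerate}
\item \emph{$P$ is unlooped and adjacent to a class $R$.} Use a star if $x<9$. Otherwise take $b=\lfloor m/3\rfloor$ noise edges $u_iv_i$ with $u_i\in P$ and $v_i\in Q$. Let $F$ consist of the $v_i$, together with $b$ vertices of $R$ if $M_{PQ}=0$. An available vertex of $P$ has $b$ neighbors in $F$. Each $u_i$ has $b+s$ neighbors in $F$, for one fixed $s\in\{\pm1\}$. Write $x-e(F)=ab+sj$ with $0\le j<b\le a=O(m)$. Add to $F$ exactly $j$ of the $u_i$ and $a-j$ further vertices of $P$.

\item \emph{$P$ has a zero row, and $Q=P$ or $Q$ is looped.} If $Q=P$, use $M\ne0$ to find a clique or a complete bipartite graph with between $x-O(m)$ and $x$ edges, and add isolated edges from $P$. If $Q$ is looped, write $x=\binom k2+j$ with $0\le j<k$, and take a $k$-clique with $j$ pendant edges.

\item \emph{$P\ne Q$ are both looped.} They are not adjacent. Greedily write $x=\binom a2+\binom b2+j$ with $0\le j<b\le a$. Take two cliques joined by a matching of size $j$.

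\item \emph{$P=Q$ is looped and there is another looped class.} We can obtain $\binom a2-j+\binom b2$ whenever $0\le j\le a/2$. Write $x=\binom a2+r$ with $0\le r<a$. If $r\ge a/2$, use $x=\binom{a+1}2-(a-r)$. Otherwise take the least $b$ with $\binom b2\ge r$, and $j=\binom b2-r\le r$.

\item \emph{$P=Q$ is looped and adjacent to an unlooped class $R$.} Stars handle bounded $x$. With $b$ vertices of $R$ and $k-b$ of $P$, we can obtain $\binom k2-\binom b2-j$ whenever $0\le 2j\le k-b$. For large $x$, take the least $k$ with $\binom k2\ge x$ and choose $b,j=O(\sqrt k)$ greedily.
\end{enumerate}

Suppose no noisy pair falls under these cases. Then the only noisy pair is $(P,P)$, where $P$ is the only looped class and has no neighbor. By Lemma \ref{pattern}(ii), the set $V'\setminus P$ is independent. Hence $|P|\ge(\frac23+\frac\delta2)n$, and at least $2n/3$ vertices of $P$ are always available. They contain a noise cycle, since a forest on $2n/3$ vertices would give a clique of size $n/3$ in $G$.

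Write $x=\binom k2-j$ with $0\le j\le k-2$. We need $k$ vertices of $P$ which span exactly $j$ noise edges. While $j'>0$ noise edges are still needed, consider a shortest available noise cycle, which is induced in the noise graph. If its length is at most $j'$, take it and continue. Otherwise take $j'$ consecutive vertices on it, then one further available noise edge, and stop. We have obtained $j$ noise edges on at most $j+2\le k$ vertices. Add available vertices one at a time until there are $k$.
\end{proof}

\subsection{A Linear Restriction}
For the rest of the paper, $(S,U)$ is $(N,\rho,D)$-admissible and $N$ is large. The \emph{weight} $w(H)$ of $H\subset U$ is the sum of its degrees in $G[S\cup U]$. Note that $w(U)\le2\mu(S)$. We first set aside a small set which can correct any error up to $\lambda:=\lceil3N^{1-\alpha}\rceil$.

\begin{lem}\label{absorb}
There are $Z\subset U$ and $B_0,\dots,B_\lambda\subset Z$ such that $|Z|\le N^{1-\alpha/2}$, $w(Z)\le N^{-\alpha/2}w(U)$, and
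$$e(S\cup B_i\cup H)=e(S\cup B_0\cup H)+i\qquad\text{for all }H\subset U\setminus Z\text{ and }0\le i\le\lambda.$$
\end{lem}
\begin{proof}
Let $c_k=\min(2^{k-1},\lceil\rho D/4\rceil)$. For some $g=O(\log N+\lambda/(\rho D))$, the subset sums of $c_1,\dots,c_g$ include $0,\dots,\lambda$. Put $b=\lceil2\log_2N\rceil$, so that $gb(D+1)\le N^{1-\alpha+o(1)}$.

We select $gb$ vertices one at a time. Let $Z$ consist of those selected so far and all their noise neighbors. At each step $U\setminus Z$ spans at least $\frac34\rho ND$ noise edges. So at least $\rho N$ of its vertices have at least $\rho D/2$ noise neighbors in $U\setminus Z$. By averaging, one of these has a closed noise neighborhood of weight at most $(D+1)w(U)/(\rho N)$. Select it, and call its noise neighbors in the current $U\setminus Z$ its \emph{fresh} neighbors. The final $Z$ has the required size and weight. No noise edge joins two selected vertices, or joins a fresh neighbor of one to a vertex selected earlier.

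Split the selected vertices into $g$ consecutive groups of size $b$. We process the groups in order while building a set $F$, initially empty. Since $2^b>(b+1)^{K_1}(bN+1)$, two distinct subsets of the $k$th group have the same number of vertices in each class and the same number of edges to $S\cup F$. Remove their intersection to obtain disjoint sets $H_k,H_k'$. Let $v$ be the last selected vertex of $H_k\cup H_k'$. Add to $F$ a set of $c_k$ fresh neighbors of $v$ whose noise edges to $v$ have the same sign.

Consider the union of $S$, the final $F$, one of $H_l,H_l'$ for each $l$, and any $H\subset U\setminus Z$. Exchanging $H_k$ and $H_k'$ changes its number of edges by exactly $c_k$, with a sign depending only on $k$. Indeed, the edges to $S$ and to the earlier part of $F$ balance by construction. For all other pairs the contributions of the pattern balance, and the only noise consists of the $c_k$ edges at $v$. Let $B_0$ consist of $F$ and the choice with fewer edges for each $k$. The exchanges give $B_1,\dots,B_\lambda$.
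\end{proof}

\subsection{Swaps of Intermediate Size}
A \emph{couple} is a pair of vertices from the same class. Two disjoint couples are \emph{linked} if exactly one noise edge joins them. We write $d_J(i)$ for the number of couples in $J$ linked to $i$. Below, $I$ and $J$ are always disjoint families, and all their couples are vertex-disjoint.

\begin{lem}\label{couples}
If $Z'\subset U$ has size $o(\rho N)$, there are families $I,J$ of couples in $U\setminus Z'$ such that $|I|\ge\rho N/10$ and $d_J(i)\ge\rho D/10$ for all $i\in I$.
\end{lem}
\begin{proof}
Remove $Z'$, then the classes with fewer than $D\log N$ remaining vertices, and then one vertex from each class of odd size. This loses $o(\rho ND)$ noise edges. Take a random perfect matching in each class. Each remaining noise edge gives a link with probability $1-O(1/\log N)$, so some outcome has at least $\rho ND/2$ links. Split the couples into $I_0$ and $J$ with at least $\rho ND/4$ links across. There are at most $N/2$ couples, each in at most $2D$ links. Hence at least $\rho N/10$ couples $i\in I_0$ have $d_J(i)\ge\rho D/10$.
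\end{proof}

\begin{lem}\label{interpolate}
Take $Z$ from Lemma \ref{absorb}. Let $I,J$ be families of couples covering a set $\Gamma\subset U\setminus Z$, and let $R\subset U\setminus(Z\cup\Gamma)$. Suppose each vertex of $R$ has at most
$$\Lambda:=\frac13\sum_{i\in I}\sqrt{d_J(i)}$$
neighbors in $S\cup Z\cup\Gamma\cup R$. Then $\Phi(G)$ contains every integer $x$ with $e(S\cup Z\cup\Gamma)\le x\le e(S\cup R)$.
\end{lem}
\begin{proof}
Let $\sigma\in\{\pm1\}^{I\cup J}$ choose one vertex from each couple. Let $h_k(\sigma)$ be the number of edges spanned by these vertices, $S\cup B_0$, and the first $k$ vertices of $R$. Changing one sign changes $h_k$ by at most $N^{1-\alpha}+2D\le\lambda$. By Lemma \ref{absorb}, every integer in $[\min h_k,\max h_k]$ belongs to $\Phi(G)$.

The function $h_k$ is a quadratic polynomial. The coefficient $a_{ij}$ of $\sigma_i\sigma_j$ is a quarter of an alternating sum of four entries of $A$. The pattern cancels in this sum, so $|a_{ij}|=\frac14$ for linked couples. Choose the signs on $J$ at random and then the signs on $I$ optimally. Khintchine's inequality gives a $\sigma$ with
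$$\sum_{i\in I,\,j\in J}a_{ij}\sigma_i\sigma_j\ge\frac1{4\sqrt2}\sum_{i\in I}\sqrt{d_J(i)}.$$
Four times the left side is an alternating sum of the four values $h_k(\pm\sigma_I,\pm\sigma_J)$. Therefore $\max h_k-\min h_k\ge\Lambda$. Since $h_k\le h_{k+1}\le h_k+\Lambda$, consecutive intervals overlap. Finally, $h_0\le e(S\cup Z\cup\Gamma)$ and $h_{|R|}\ge e(S\cup R)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sparse}]
Write $\mu=\mu(S)$. Apply Lemma \ref{couples}, where $Z'$ consists of $Z$ and the at most $32/\eta$ vertices of weight above $\eta\mu/16$. Greedily split each of $I$ and $J$ into at most $17/\eta$ parts of weight at most $\eta\mu/4$. The square root is subadditive, so some parts $I',J'$ satisfy
$$\frac13\sum_{i\in I'}\sqrt{d_{J'}(i)}\ge\frac13\Big(\frac\eta{17}\Big)^2\frac{\rho N}{10}\sqrt{\frac{\rho D}{10}}\ge10^{-5}\eta^2\rho^{3/2}\sqrt D\,N.$$
Apply Lemma \ref{interpolate} to $I',J'$ with $R=U\setminus(Z\cup\Gamma)$. Since $w(Z\cup\Gamma)\le\eta\mu$, we have $e(S\cup Z\cup\Gamma)\le e(S)+\eta\mu$ and $e(S\cup R)\ge e(S)+(1-\eta)\mu$.
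\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
Put $m=\sqrt x$ and $t=10^4$. Lemma \ref{couples} with $Z'=Z$ gives
$$|I|\ge\frac{aCm}{10j^2},\qquad d_J(i)\ge\frac{a^2C2^j}{10j^2}\quad(i\in I).$$
Form $J'$ by keeping each couple of $J$ with probability $1/(5C)$. Then $|J'|\le m/8$ with probability $1-e^{-\Omega(m)}$.

Each $d_{J'}(i)$ is binomial, with at least $2t$ trials and mean $\nu\ge\nu_j:=a^22^j/(50j^2)\ge a^2/100$. It is at least $\max(t,\nu_j/2)$ with probability at least some $p>0$ which depends only on $a$. For $\nu\ge2t$ this follows from Chebyshev's inequality. For smaller $\nu$, the value $t$ has probability at least $(\nu/2)^te^{-2\nu}/t!$.

We can therefore fix $J'$ of size at most $m/8$ for which at least $p|I|/2$ couples of $I$ satisfy this bound. Let $I'$ consist of $\min(\lceil p|I|/2\rceil,\lfloor m/8\rfloor)$ of them. The ratio $\sqrt{\nu_j}/j^2$ is bounded below in terms of $a$, so for large $C$,
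$$\sum_{i\in I'}\sqrt{d_{J'}(i)}\ge\min\Big(100\lfloor m/8\rfloor,\ \frac{paCm}{20j^2}\sqrt{\nu_j/2}\Big)\ge12m.$$

The set $\Gamma$ covered by $I'$ and $J'$ has at most $m/2$ vertices, and $|Z|=o(m)$. Thus $e(Z\cup\Gamma)\le x$. Let $R$ be the union of disjoint subsets of $P$ and $Q$, each of size $\lceil3m/2\rceil$ and avoiding $Z\cup\Gamma$. The noise degrees are $o(m)$, so $e(R)\ge(\frac94-o(1))m^2\ge x$. Since $|Z\cup\Gamma\cup R|\le4m$, Lemma \ref{interpolate} gives $x\in\Phi(G)$.
\end{proof}

\end{document}
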